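\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}\newcommand{\V}{\mathcal V}
\newcommand{\Zed}{\mathcal Z}
\newcommand{\Vh}{\widehat{\mathcal V}}\newcommand{\Lh}{\widehat{\mathcal L}}
\newcommand{\ZK}{\widehat{\mathcal Z}^{\mathsf K}}
\newcommand{\ZB}{\widehat{\mathcal Z}^{\mathsf B}}
\newcommand{\TK}{\widehat\Theta^{\mathsf K}}
\newcommand{\TB}{\widehat\Theta^{\mathsf B}}
\newcommand{\CH}{\widehat{\mathrm{CH}}{}^r_{\C}(\M^*)}
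\newcommand{\x}{\mathbf x}\newcommand{\bb}{\mathbf b}
\newcommand{\lam}{\boldsymbol\lambda}
\newcommand{\sa}{\mathsf a}\newcommand{\ah}{\widehat{\mathsf a}}
\newcommand{\sg}{\mathsf g}\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\covol}{covol}
\newcommand{\Exc}{\mathrm{Exc}}

\title{Two arithmetic theta lifts in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ehlen and Sankaran showed that two natural generating series of arithmetic
divisors on a compactified integral model of a $U(n-1,1)$ Shimura variety differ
by a non-holomorphic modular form. We consider special cycles of every
codimension $r\le n$. Together with explicit boundary cycles, Kudla's Green
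currents define classes in the arithmetic Chow groups of the toroidal
compactification of Kr\"amer's model. We prove that their generating series
converges to a Hermitian modular form of degree $r$ and weight $n$, as predicted
by Kudla. No prime is inverted, and all singular coefficients are included. We
deduce that there is also a holomorphic arithmetic theta function, and that the
difference of the two has trivial cuspidal holomorphic projection.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper extends the comparison of arithmetic theta functions made by Ehlen and
Sankaran \cite{ES} from divisors to cycles of arbitrary codimension, and proves
that each of the two theta functions is itself modular.

Let $k\subset\C$ be an imaginary quadratic field with odd discriminant $-D$, ring
of integers $\OO$ and quadratic character $\chi$. For $n\ge2$, let $\M^*$ be the
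toroidal compactification over $\OO$ of Kr\"amer's model of the Shimura varieties
attached to self-dual Hermitian lattices of signature $(n-1,1)$. Its
Kudla--Rapoport divisors can be equipped with Kudla's or with Bruinier's Green
functions. After corrections at the boundary one obtains two generating series,
$\TK_1$ and $\TB_1$. The main theorem of \cite{ES} says that $\TK_1-\TB_1$ is
modular and orthogonal to cusp forms. Bruinier, Howard, Kudla, Rapoport and Yang
\cite{BHKRY} proved that $\TB_1$, and hence $\TK_1$, is modular for $n\ge3$; for
$n=2$ see \cite{HSY}.

Kudla's programme \cite{Ku2} predicts modularity in every codimension; see
\cite[Conjecture 6.1]{BZ} for a recent account of the orthogonal case. For
$T\in\Herm_r(\OO)$ and a positive definite $v\in\Herm_r(\C)$, we define a class
\[
\ZK(T,v)=\big(\text{Kudla--Rapoport cycle}+\text{boundary cycle},\
\text{Kudla's Green current}\big)\in\CH .
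\]
Its curvature is the $T$-th coefficient of the Kudla--Millson theta form. The
boundary cycle is explicit. A boundary component is an abelian scheme attached to
a definite lattice $\Lambda$ of rank $n-2$, and there is a Hermitian form $\ah$ on
$\Lambda$ with values in its arithmetic Picard group. Each $\lam\in\Lambda^r$ with
Gram matrix $T$ contributes
\begin{equation}\label{eq:bdy}
\frac1{\det(4\pi v)}\sum_{i=0}^{r-1}\frac1{i!}\,
\tr\big(4\pi v\,\ah(\lam)\big)^i\,(-\tr\ah)^{r-1-i},
\end{equation}
where $\ah(\lam)$ is the Gram matrix for $\ah$. When $r=1$ this is the
multiplicity $1/4\pi v$ found by Howard \cite{Ho1}. Let $\Gamma_r$ be the
Hermitian modular group of degree $r$ and level $\Gamma_0(D)$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $1\le r\le n$. The series
\[
\TK_r(\tau)=\sum_{T\in\Herm_r(\OO)}\ZK(T,v)\,q^T
\]
is a non-holomorphic modular form of weight $n$ for $\Gamma_r$ with values in
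$\CH$.
\end{theorem}

As in \cite{ES}, this means that there is an identity of Fourier series
\begin{equation}\label{eq:meaning}
\TK_r(\tau)=\sum_i f_i(\tau)\,\widehat Z_i+(0,s(\tau)).
\end{equation}
The sum is finite and the $f_i$ are modular forms of moderate growth. The series
$s(\tau)$ converges weakly to a current on $\M^*(\C)$ that is smooth off the
boundary, and whose value on any test form is a modular form of moderate growth.
For example, when $r=n$ the arithmetic degrees of all the classes $\ZK(T,v)$ are
the coefficients of a modular form.

\begin{theorem}\label{thm:two}
There are classes $\ZB(T)\in\CH$, independent of $v$ and zero unless $T\ge0$,
with the following properties.
\begin{enumerate}
\item $\ZB(T)$ differs from $\ZK(T,v)$ only by boundary cycles and a current, and
its curvature is smooth off the boundary.
\item $\TB_r=\sum\ZB(T)q^T$ is a holomorphic modular form of weight $n$.
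\item $\TK_r-\TB_r$ is modular and has trivial cuspidal holomorphic projection.
\end{enumerate}
\end{theorem}

These properties determine the cuspidal part of $\TB_r$; the remaining part
involves a choice. We work throughout with the scalar-valued series, as in
\cite{BHKRY}, and do not treat the other components of the vector-valued series of
\cite{ES}.

For $r>1$, the closest earlier results omit some of the structure in
Theorem~\ref{thm:main}. Raum \cite{Ra} proves modularity in the Chow group of the
open generic fibre. On the complex compactification, Greer and Tayou \cite{GT}
treat cohomology classes, using theta series with polynomial weights like those in
\eqref{eq:bdy}, and Bruinier, Rosu and Zemel \cite{BRZ} treat zero-cycles. In the
orthogonal case, Howard and Madapusi \cite{HM} work on open integral models
without Green currents. Sankaran \cite{Sa} includes Green currents, and shows on
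compact generic fibres that the Fourier--Jacobi coefficients are Jacobi forms.

Following Zhang \cite{Zh} and Sankaran, we prove invariance under $GL_r(\OO)$ and
then study Fourier--Jacobi coefficients. The invariance is a product formula: a
change of basis alters the Green current and the vertical cycles by the local
absolute values of a single element of $k^\times$. The Fourier--Jacobi
coefficients lead to divisors on special cycles, which may be singular or
vertical. We test these on curves, and map each curve to many larger Shimura
varieties by means of neighbouring lattices. This is a variant of the embedding
trick of \cite{HM,HSY}, and it reduces the question to the divisor case, which we
use as an input. Finally, convergence follows from an induction modelled on that
of Pollack \cite{Po}, with a Sturm bound that allows non-holomorphic forms and
needs only one cusp.

Section 2 collects the results on modular forms, Section 3 studies the Green
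currents, and Section 4 contains the arithmetic arguments.

\section{Theta series and a Sturm bound}

\subsection{Hermitian modular forms}
Hermitian forms are linear in the first variable, and a tuple $\x$ has Gram matrix
$T(\x)=((x_j,x_i))_{ij}$. For $G\ge1$ we write $F\prec G$ if $|F|\le CG^C$ for
some constant $C$. Let $\HH_r$ be the set of $\tau\in M_r(\C)$ with
$v=(\tau-\tau^*)/2i>0$, and put
\[
q^T=e^{2\pi i\tr T\tau},\qquad \|v\|=\tr v+\tr v^{-1}.
\]
The group $\Gamma_r$ consists of the matrices
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in U(r,r)$ with entries
in $\OO$ and $c\equiv0\bmod D$. We embed $\Gamma_0(D)$ in it through the last
coordinate.

\begin{lemma}\label{lem:gen}
The group $\Gamma_r$ is generated by $\Gamma_0(D)$ and the elements with $c=0$.
\end{lemma}
\begin{proof}
We have $\Gamma_1=\OO^\times\Gamma_0(D)$, so let $r\ge2$. Conjugating by
$GL_r(\OO)$, we see that the subgroup generated contains the lower unipotent
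matrices with $c\in D\Herm_r(\OO)$. Let $(a,c)\in\OO^r\times D\OO^r$ be the first
column of an element of $\Gamma_r$.

We claim that $a+bc$ is unimodular for some $b\in\Herm_r(\OO)$. Over $\C$, the
locus of bad $b$ is empty or has codimension $r\ge2$. Modulo a non-split prime it
is empty or a proper affine subspace, and modulo a split prime $p$ it has density
at most $2/p^2$. The claim follows from Ekedahl's sieve \cite{Ek}.

Using $GL_r(\OO)$ we may now take $a$ to be the first basis vector, and a lower
unipotent matrix then makes $c=0$. The stabilizer of this column is generated by
$\Gamma_{r-1}$ and elements with $c=0$, and we conclude by induction.
\end{proof}

For $\tau\in\HH_r$ and a tuple $\x$, write
\begin{equation}\label{eq:iw}
4\pi v=u\,\mathrm{diag}(t_1,\dots,t_r)\,u^*,\qquad
x_j'=\sum_{i\le j}u_{ij}x_i ,
\end{equation}
with $u$ upper triangular and unipotent. Then $t_r=4\pi\operatorname{Im}\tau_{rr}$,
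and the $t_j$ and $u_{ij}$ with $j<r$ are invariant under $\Gamma_0(D)$. The Weil
representation of $U(r,r)$ restricts to a tensor product on
$U(r-1,r-1)\times U(1,1)$, which gives the following standard fact.
\begin{itemize}
\item[(J)] Let $\sum_xF(x,4\pi v)q^{(x,x)}$ be a theta series for $\Gamma_0(D)$,
possibly vector-valued, attached to a Schwartz function of pure weight. For fixed
$x_1,\dots,x_{r-1}$, the function $\sum_{x_r}F(x_r',t_r)q^{T(\x)}$ on $\HH_r$
obeys the same transformation law.
\end{itemize}
We use three choices of $F$. On a definite space we take $F=1$, or
$F=P(x)-t^{-1}\tr P$ for a Hermitian form $P$; the latter raises the weight by
two. On an indefinite space we take the Kudla--Millson form \cite{KM}.

By (J) and Lemma~\ref{lem:gen}, the series $\theta=\sum_{\x\in\OO^r}q^{T(\x)}$
transforms under $\Gamma_r$ with weight one and a character. A \emph{modular form
of weight $n$} will mean a smooth function $f\prec\|v\|$ on $\HH_r$ that
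transforms like $\theta^n$.

\subsection{Neighbouring lattices}
Let $Y$ be a positive definite integral Hermitian $\OO$-lattice, with Hermitian
dual $Y^\vee$ and discriminant $d(Y)=[Y^\vee:Y]^{1/2}$. The vector $\theta_Y$ with
components $\theta_{Y,\mu}=\sum_{w\in\mu+Y}q^{(w,w)}$ has weight $\rk Y$ for a
unitary representation $\omega_Y$ of $\Gamma_0(D)$ on $\C[Y^\vee/Y]$. This
representation is trivial on $\Gamma(Dd(Y))$.

Let $\ell\nmid Dd(Y)$ be prime. An \emph{$\ell$-neighbour} of $Y\oplus\OO^N$ is a
lattice $Y'$ that agrees with it away from $\ell$ and is self-dual at $\ell$. Then
$Y'^\vee/Y'=Y^\vee/Y$ and $\omega_{Y'}=\chi^N\omega_Y$.

\begin{lemma}\label{lem:span}
Let $H\colon\HH_1\to\C[Y^\vee/Y]^{\OO^\times}$ be continuous, and fix $\ell_0$.
Suppose that $\sum_\mu H_\mu\theta_{Y',\mu}=0$ for all $N\ge1$, all $\ell>\ell_0$
and all $\ell$-neighbours $Y'$ of $Y\oplus\OO^N$. Then $H=0$.
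\end{lemma}
\begin{proof}
It suffices to show that the $\theta_{Y'}$ span the $\OO^\times$-invariants over
the field of Laurent series in $q^{1/d(Y)}$, for they then span at all $\tau$
outside a discrete set. So we may assume that the $H_\mu$ are Laurent series.

Put $Y_1=Y\oplus\OO^N$, of rank $\rho$. Fix $C>0$, $\mu\in Y^\vee$ and $b\in\Z$,
and let $w_0=(\mu,1,b,0,\dots,0)\in Y_1^\vee$. We claim that for some $N$ and $Y'$,
the dual $Y'^\vee$ contains $w_0$ and all its vectors of norm at most $C$ lie in
$\OO w_0$. Granting this and letting $C\to\infty$, we get
$\sum_{a\in\OO}H_{a\mu}q^{|a|^2(w_0,w_0)}=0$. Letting $b\to\infty$ gives first
$H_0=0$ and then $H_\mu=0$.

To prove the claim, take a large prime $\ell=\varpi\bar\varpi$ with
$\varpi\in\OO$. A line $\mathfrak z\subset Y_1^\vee/\varpi$ defines a neighbour:
enlarge $Y_1$ at $\varpi$ by $\varpi^{-1}\mathfrak z$, and take the dual lattice
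at $\bar\varpi$. A vector of $Y_1^\vee$ lies in $Y'^\vee$ exactly when it is
orthogonal to $\mathfrak z$. At least $\ell^{\rho-2}$ lines are orthogonal to
$w_0$. Only $O_N(\ell^{\rho-3})$ of these are also orthogonal to some vector of
$Y_1^\vee\setminus\OO w_0$ of norm at most $C$.

A vector $w\in Y'^\vee\setminus Y_1^\vee$ determines $\mathfrak z$. If
$(w,w)\le C$, then $(w,w)$ and $(w,w_0)$ lie in finite sets independent of $N$ and
$\ell$. We count the possibilities for $\varpi w\in Y_1^\vee$. First omit the last
three coordinates and the coordinate in which $w_0$ has the entry $1$. The
remaining ones lie in a ball of radius $\sqrt{C\ell}$, which gives at most
$\epsilon_N\ell^{\rho-4}$ choices for large $\ell$. Here $\epsilon_N\to0$, because
the unit ball of $\C^m$ has volume $\pi^m/m!$. The value of $(w,w_0)$ leaves
$O(1)$ choices for the next coordinate. The norm leaves $O(\ell^2)$ choices for
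the last three, by the coefficient bound for a modular form of weight three. These
two constants are independent of $N$. Taking $N$ and then $\ell$ large, we find a
line that avoids both exceptional sets.
\end{proof}

\subsection{A Sturm bound for non-holomorphic forms}
The bound below is uniform in the representation, and its hypothesis on Fourier
coefficients concerns only the cusp $\infty$.

\begin{lemma}\label{lem:sturm}
Given $\kappa\in\Z$ and $K\ge0$, there are constants $M$ and $K'$ with the
following property. Let $f=\sum_mf_m(v)q^m$ be a smooth function on $\HH_1$ of
weight $\kappa$ for a unitary representation of $\Gamma_0(D)$ trivial on
$\Gamma(N)$, where $D\mid N$. Suppose that $f\prec\|v\|$, with any constant, and
that
\[
|\partial f/\partial\bar\tau|\le\|v\|^K,\qquad
\sum_{m\le M}|f_m(1)|^2e^{-4\pi m}\le1 .
\]
Then $|f(\tau)|\le(N\|v\|)^{K'}$.
\end{lemma}
\begin{proof}
Let $\gamma$ run through representatives of $\Gamma_0(D)\backslash SL_2(\Z)$. Let
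$S$ be the maximum of $|f|$ on the $\gamma$-translates of the rectangle
$|\operatorname{Re}\tau|\le D$, $\frac12\le v\le2$.

The $v$-derivatives of the coefficients of $f|\gamma$ are $-2i$ times the
coefficients of $\partial(f|\gamma)/\partial\bar\tau$, and this function is
$\prec v$ for $v\ge1$. Integrate from $v=1$ when $m\ge0$, and from $\infty$ when
$m<0$. In the latter case $m\le-1/N$, and the coefficient tends to zero at
$\infty$ by the growth assumption. By Parseval's identity, the root mean square of
$f|\gamma$ at height $v$ is $O(S+(Nv)^{K_1})$. The norm of $f|\gamma$ has period
$D$, so the Cauchy--Pompeiu formula turns this into a pointwise bound. Hence
\[
|f(\tau)|\ll(S+N^{K_2})\|v\|^{K_2}\qquad(\tau\in\HH_1),
\]
with constants depending only on $D$, $\kappa$ and $K$.

It remains to show that $S\ll N^{K_2}$ if $M$ is large. Otherwise there is a
sequence of examples with $M\to\infty$ and $S/N^{K_2}\to\infty$. The functions
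$f/S$ are locally uniformly bounded, and their $\bar\tau$-derivatives tend to
zero. Along a subsequence, their inner products with suitable unit vectors
converge locally uniformly to a non-zero holomorphic function. On the line $v=1$,
however, the terms of $f/S$ with $m\le M$ have root mean square at most $1/S$.
Integrating from $v=\frac12$ shows that the other terms have root mean square
$O(e^{-\pi M}+1/S)$. So the limit vanishes on this line, a contradiction.
\end{proof}

\section{Green currents and archimedean generating series}

Let $L$ be a self-dual lattice of signature $(n-1,1)$. Let $X$ be the quotient by
$U(L)$ of the space of negative lines in $L_\R$, and let $X^*$ be its toroidal
compactification. Currents on orbifolds are defined on finite covers. We put
$dd^c=\frac i{2\pi}\partial\bar\partial$, and write $\equiv$ for congruence modulo
$\operatorname{im}\partial+\operatorname{im}\bar\partial$ on $X^*$.

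\subsection{Kudla's Green currents}
A vector $x\in L_\R$ defines a section $s_x\colon z\mapsto(z,x)$ of the dual
tautological bundle, with $\|s_x\|^2=|(z,x)|^2/|(z,z)|$. Let $\Omega$ be the Chern
form of this bundle. Kudla's Green function and the Kudla--Millson form are
\[
\xi(x,t)=\int_t^\infty e^{-a\|s_x\|^2}\frac{da}a,\qquad
\varphi(x,t)=e^{-t\|s_x\|^2}\Big(\Omega+
\frac{it}{2\pi}\langle\nabla s_x,\nabla s_x\rangle\Big).
\]
For $x\ne0$ we have $dd^c\xi+\delta_{s_x=0}=\varphi$. Along $s_x=0$, the function
$\xi+\log(t\|s_x\|^2)$ takes the value $-\gamma_0$, where $\gamma_0$ is Euler's
constant.

Let $B$ be the boundary component attached to an isotropic vector $e$. Put
$\fn=L\cap ke$, viewed as a lattice in $\C$, and $\Lambda=(L\cap e^\perp)/\fn$.
Choose an isotropic $e'$ with $(e,e')=1$. Near $B$ we use the coordinates
\[
z=e'+\zeta+\zeta_0e\quad(\zeta\in\Lambda_\R),\qquad y=\pi|(z,z)|/\covol\fn .
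\]
Up to a finite group, $B$ is a torus with coordinate $\zeta$, and a neighbourhood
of $B$ is a disc bundle with squared radius $e^{-y}$. We have
\[
dd^cy=\nu-\delta_B,\qquad \nu=-\tr\sa,\qquad
\sa(\lambda)=\frac{i\,d(\zeta,\lambda)\wedge d\overline{(\zeta,\lambda)}}{2\covol\fn}.
\]
Let $\sg$ be the Green function of the origin of $\C/\bar\fn$ with invariant
curvature and mean zero. Let $x\in e^\perp$ have image $\lambda\in\Lambda_\R$.
Poisson summation under the integral defining $\xi$, followed by $dd^c$, gives
\begin{equation}\label{eq:poisson}
\sum_{a\in\fn}\xi(x+ae,t)=\sg(s_x)+\frac yt+\varepsilon,\qquad
\sum_{a\in\fn}\varphi(x+ae,t)=\sa(\lambda)+\frac\nu t+dd^c\varepsilon .
\end{equation}
Here $\varepsilon$ is a Fourier series in $s_x$ without constant term. Its
coefficient at a frequency $b$ is a constant times $|b|^{-2}e^{-C|b|^2y/t}$, with
$C>0$. So for every $N$, each derivative of $\varepsilon$ times $y^N$ is
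$\prec(1+|\lambda|)(t+t^{-1})$, uniformly in $x$.

We regard $\x\in L^r$ as a map $\OO^r\to L$. A \emph{basis} will mean a basis
$\bb=(b_1,\dots,b_r)$ of $\C^r$ consisting of real multiples of vectors of $k^r$.
It is a \emph{frame} if $\OO^r=\bigoplus P_jb_j$, where each $P_j\subset\C$ is a
lattice with the covolume of $\OO$. The $P_j$ need not be free $\OO$-modules. Given
a basis, we put $x_j=\x(b_j)$, express $T$ and $v$ in this basis, and define $t_j$
and $x_j'$ by \eqref{eq:iw}.

Fix a smooth function $\psi$ on $X$ that equals $\log y$ near the boundary. Then
$\Omega_0=\Omega-dd^c\psi$ vanishes near the boundary. Call $j$ \emph{degenerate}
for $\x$ if $x_j$ lies in the span of $x_1,\dots,x_{j-1}$. Put
\[
\varphi_j=\varphi(x'_j,t_j),\qquad
\xi_j=\begin{cases}\psi-\log t_j&\text{if $j$ is degenerate},\\
\xi(x_j',t_j)&\text{otherwise.}\end{cases}
\]
Let $\delta_j$ be the current of integration over $\{s_{x_1}=\dots=s_{x_j}=0\}$,
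multiplied by one factor $\Omega_0$ for each degenerate index $\le j$. Then
$dd^c(\delta_{j-1}\xi_j)=\delta_{j-1}\varphi_j-\delta_j$. Write
$\varphi_{>j}=\varphi_{j+1}\cdots\varphi_r$, and define currents on $X$ by
\[
g_j^\circ(T,v)=\sum_{T(\x)=T}\delta_{j-1}\,\xi_j\,\varphi_{>j}.
\]
For $\det T\ne0$, their sum is Kudla's star product \cite{Ku1}.

We next define the boundary terms, first for a frame. Fix $\lam\in\Lambda^r$. Its
lifts to $(L\cap e^\perp)^r$ all have the same Gram matrix. Their coordinates run
independently through cosets of lattices $\fn_je$ with $\covol\fn_j=\covol\fn$.
Near $B$, the sum of $\delta_j$ over the lifts of $\lambda_1,\dots,\lambda_j$ is
the pullback of a cycle $\delta_j^B$ on $B$, which is zero if these vectors are
dependent. On $\delta^B_{j-1}$, the sum of $\xi_j$ over the lifts of $\lambda_j$
has the form $\sg_j+y/t_j+\varepsilon$. The function $\sg_j$ is the one in
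\eqref{eq:poisson}, except on components where one lift is degenerate; there it is
a constant independent of $v$. Put
\begin{equation}\label{eq:Q}
\Phi_j=\sa(\lambda_j')+\nu/t_j,\qquad Q_r=0,\qquad
Q_{j-1}=t_j^{-1}\Phi_{>j}+\sa(\lambda'_j)Q_j .
\end{equation}
Thus $Q_j$ is the polynomial $\big(\Phi_{>j}-\prod_{l>j}\sa(\lambda_l')\big)/\nu$.

\begin{definition}
The Green current of index $T$ is
\[
g(T,v)=\sum_{j=1}^r\Big(g_j^\circ(T,v)-
\sum_B\sum_{T(\lam)=T}\delta_B\,\delta_{j-1}^B\,\sg_j\,Q_j\Big).
\]
\end{definition}

For an arbitrary basis, split $L^r$ into cosets of a lattice that is a direct sum
along the basis. Pass to a cover of $X$ on which these cosets are invariant, and
let $\delta_B$ still denote $\nu-dd^cy$. Then $y/t_j$ and $\Phi_j$ acquire the
factor $m_j=\covol\fn/\covol\fn_j$, and we multiply $Q_j$ by $\prod_{l>j}m_l$.
This product is the density of the completions of $(x_1,\dots,x_j)$ to a lift of
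$\lam$, so the result is independent of the splitting.

Finally, suppose $T\ge0$ is singular. Let $\delta'_T$ be
$\Omega_0^{r-\rk T-1}$ times the current of integration over
$\sum_{T(\x)=T}\{s_\x=0\}$. For all other $T$ put $\delta_T'=0$.

\subsection{Behaviour at the boundary}
Call a current near $B$ \emph{negligible} if its coefficients in the coordinates
$(\zeta,\zeta_0)$ are measures whose mass on $\{R\le y\le R+1\}$ decays faster
than any power of $R$. A cutoff argument shows that such currents contribute no
boundary terms to Stokes' theorem on $X^*$.

\begin{lemma}\label{lem:est}
Near $B$, the current $g_j^\circ(T,v)$ differs from
$\sum_{\lam}\delta^B_{j-1}(\sg_j+y/t_j)\Phi_{>j}$ by a negligible current. For
every smooth form $\eta$ on $X^*$,
\[
\sum_T|q^T|\int_X|g_j^\circ(T,v)\wedge\eta|\ \prec\ \|v\|.
\]
The same bound holds for the boundary terms of $g$, for
$\sum_\x\delta_j\varphi_{>j}$, for $\delta_T'$, and for their derivatives in $v$.
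\end{lemma}
\begin{proof}
Cover $X$ by a compact set and by slabs $R\le y\le R+1$ in which $\zeta$ and
$\operatorname{Im}\zeta_0$ are bounded. On a slab, the majorant of
$x=ae+\lambda+a'e'$ satisfies
\[
(x,x)_z:=(x,x)+2\|s_x\|^2\asymp|a|^2/R+|\lambda|^2+R|a'|^2 .
\]
We have $\xi(x,t)\le e^{-\rho}\log(1+1/\rho)$ with $\rho=t\|s_x\|^2$. The support
of $\delta_{j-1}$ lies in an affine subspace, and for non-degenerate $j$ the
section $s_{x_j}$ restricts to a non-zero affine function on it. Up to fixed
scalars, both are defined over $k$, with heights polynomial in $\x$. Hence the term
of $\x$, multiplied by $|q^T|$, has mass at most a polynomial in $R$, $\|v\|$ and
$\x$, times
\[
\exp\Big(-C\sum_i(x_i,x_i)_z/\|v\|\Big),\qquad C>0.
\]
The sum of these masses is $\prec R\|v\|$. The compact set is treated in the same
way.

The tuples with some $a'\ne0$ gain a factor $e^{-C'R/\|v\|}\ll_N(\|v\|/R)^N$. For
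the other tuples, apply \eqref{eq:poisson} successively to the lifts of
$\lambda_r,\lambda_{r-1},\dots,\lambda_j$. At each stage the error is uniform in
the remaining lifts, whose absolute sum is $\prec R\|v\|$. This gives the stated
main term, and a remainder whose mass times $R^N$ is $\prec\|v\|$ for every $N$.
The main term is a pullback from $B$ plus $y$ times such a pullback, so it is
integrable against $\eta$ with a polynomial bound. The other assertions follow from
the same estimates; differentiation in $v$ only introduces polynomial factors.
\end{proof}

Thus $g(T,v)$ is a current on $X^*$. Put
\[
U_j=\sum_\x\delta_j\varphi_{>j}-\sum_{B,\lam}\delta_B\delta_j^BQ_j .
\]
We have $dd^c(\delta^B_{j-1}\sg_j)=\delta^B_{j-1}\sa(\lambda_j')-\delta_j^B$.
Together with the lemma and \eqref{eq:Q}, this shows that $dd^c$ of the $j$-th
summand of $g$ is $U_{j-1}-U_j$. Therefore
\begin{equation}\label{eq:green}
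U_0\equiv U_1\equiv\dots\equiv U_r,\qquad dd^cg(T,v)=U_0-U_r .
\end{equation}
All of this applies equally to sums over cosets of other lattices.

\subsection{Change of basis}
For $T\ge0$, call $j$ degenerate if $b_j$ lies in the span of $\ker T$ and
$b_1,\dots,b_{j-1}$. Fix a basis of $k^r/\ker T$, and use it to define
\[
J(\bb)=\det(b_j: j\text{ non-degenerate})\,/\det(b_1,\dots,b_r).
\]
For other $T$ put $J(\bb)=1$. The invariance of star products on symmetric domains
goes back to \cite{Ku1}; see \cite{GaS} for the general case. We need a version
that includes the boundary.

\begin{proposition}\label{prop:basis}
The class of $g(T,v)+\log|J(\bb)|^2\,\delta'_T$ modulo
$\operatorname{im}\partial+\operatorname{im}\bar\partial$ is independent of $\bb$.
\end{proposition}
\begin{proof}
\emph{Triangular changes.} An upper unipotent change of basis alters neither $g$
nor $J$. Replacing $b_j$ by $cb_j$ affects only the terms in which $j$ is
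degenerate, and adds $\log|c|^2$ to their $\xi_j$ and $\sg_j$. The coefficient of
$\log|c|^2$ is the current $U_{j-1}$ formed from these tuples with $x_j$ deleted.
By \eqref{eq:green} it is congruent to $\delta'_T$ if $T\ge0$ and $j$ is degenerate
for $T$, and to zero otherwise. In the first case $J$ is divided by $c$, as
required. In particular we may rescale so that all $m_j$ equal $1$.

\emph{Exchange of $b_j$ and $b_{j+1}$ when $u_{j,j+1}=0$.} Only the summands $j$
and $j+1$ of $g$ change. Work on $\delta_{j-1}$, and take vectors modulo
$x_1,\dots,x_{j-1}$. Consider the exact current
\[
\{F,G\}=\tfrac i{2\pi}\big(\partial(F\bar\partial G)+\bar\partial(G\partial F)\big).
\]
We have $\{F,F\}=0$. If the logarithmic singularities of $F$ and $G$ have no common
component, then $\{F,G\}=Fdd^cG-Gdd^cF$.

Let $F$ and $G$ be the function $\xi_j$ before and after the exchange. If they have
no common singular component, the old interior terms minus the new ones equal
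$\{F,G\}\varphi_{>j+1}$. Otherwise $x_{j+1}=cx_j\ne0$, and $F-G$ is smooth, with
value $\log(|c|^2t_{j+1}/t_j)$ on the common divisor $W$. Using $\{F,G\}=\{F-G,G\}$,
we find that the difference is
\[
\big(\{F,G\}+\log|c|^2\delta_W\big)\varphi_{>j+1}.
\]
The number $c$ is determined by $T$.

Now sum over $\x$. The proof of Lemma~\ref{lem:est} applies to the primitives
$F\bar\partial G$ and $G\partial F$. Up to negligible terms, it replaces $F$ and
$G$ near $B$ by $F_B+y/t_j$ and $G_B+y/t_{j+1}$, where $F_B$ and $G_B$ are the
function $\sg_j$ before and after the exchange. Since $dd^cy=\nu-\delta_B$, the sum
of the interior brackets, extended by zero, is congruent to
\begin{equation}\label{eq:res}
\sum_{B,\lam}\delta_B\delta^B_{j-1}\big(F_B/t_{j+1}-G_B/t_j\big)\Phi_{>j+1}.
\end{equation}
In the boundary terms of $g$, substitute
$Q_j=t_{j+1}^{-1}\Phi_{>j+1}+\sa(\lambda'_{j+1})Q_{j+1}$. The first part, together
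with its counterpart after the exchange, cancels \eqref{eq:res}. By the same
bracket calculation on $B$, what remains is
\[
-\sum_{B,\lam}\delta_B\delta^B_{j-1}
\big(\{F_B,G_B\}+\log|c|^2\delta_{W_B}\big)Q_{j+1},
\]
where $W_B$ is the common part of the two divisors. The brackets are exact. So the
old $g$ minus the new one is congruent to $\log|c|^2$ times the current $U_j$
formed from the tuples with $x_{j+1}=cx_j$, with $x_{j+1}$ deleted. By
\eqref{eq:green} this is $\log|c|^2\delta'_T$. For $T\ge0$ the exchange multiplies
$J$ by $\pm c$ in this case, and by $\pm1$ in all other cases, as required.

\emph{Variation of $v$.} It remains to remove the condition $u_{j,j+1}=0$. It
suffices to show that the derivative of the class of $g$ in $v$ is independent of
the basis. Put
\begin{gather*}
\sigma_j=\sqrt{t_j}\,s_{x_j'},\qquad
W_{jl}=\tfrac i{2\pi}\langle\nabla\sigma_j,\nabla\sigma_l\rangle,\qquad
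\Sigma_m=\sum_{0\le a\le m}\frac{\Omega^{m-a}(\tr W)^a}{a!},\\
\Psi=e^{-\sum\|\sigma_j\|^2}\big(\Sigma_{r-1}\mathbf 1-\Sigma_{r-2}W\big).
\end{gather*}
A variation of $v$ gives $\dot\sigma_l=\sum_{j\le l}\epsilon_{jl}\sigma_j$. We claim
that
\begin{equation}\label{eq:var}
\dot g\equiv-\sum_\x\sum_{j,l}(\epsilon+\epsilon^*)_{jl}\Psi_{jl}.
\end{equation}
The right side is unchanged by unitary substitutions of the $\sigma_j$, so it is
independent of the basis. Since $\nabla\sigma_j\wedge\nabla\sigma_j=0$, we have
\[
\Psi_{11}=e^{-\|\sigma_1\|^2}\varphi_{>1},\qquad
\Psi_{12}=-e^{-\|\sigma_1\|^2-\|\sigma_2\|^2}W_{12}\varphi_{>2},
\]
and similarly for the other entries. By Poisson summation as before,
$\sum_\x\Psi_{jl}$ is $y$ times an invariant form on $B$, plus a negligible form.
Hence both sides of \eqref{eq:var} are continuous in $v$.

We may therefore assume that $v$ is rational and, after a unipotent change,
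diagonal. By the exchanges already treated, it is enough to consider
$\epsilon_{11}$ and $\epsilon_{12}$. The first case is the identity
$t_1\partial\xi_1/\partial t_1=-e^{-\|\sigma_1\|^2}$, as the boundary terms do not
involve $t_1$.

In the second case only the first summand of $g$ varies. The coefficient of
$\epsilon_{12}$ in $\dot\varphi_2$ is $\partial\beta$, where
$\beta=\frac i{2\pi}e^{-\|\sigma_2\|^2}\langle\sigma_1,\nabla\sigma_2\rangle$, and
\[
\xi_1\,\partial\beta\,\varphi_{>2}=\partial(\xi_1\beta\varphi_{>2})-\Psi_{12}.
\]
The sum of $\beta$ over the lifts of $\lambda_2$ has as main term a constant
multiple of $s_{x_1}d\bar s_{x_2}$. Thus, up to a negligible form,
$\sum\xi_1\beta\varphi_{>2}$ is a combination of forms pulled back from $B$ with
coefficients of polynomial growth in $y$. It leaves no residue on $B$. The
corresponding variation of the boundary term is $\sg_1ds_{x_1}$ times an invariant
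form. This is $\partial$-exact, because $\sg$ has mean zero. The coefficient of
$\bar\epsilon_{12}$ is the complex conjugate, and \eqref{eq:var} follows.
\end{proof}

\section{Arithmetic theta functions in arbitrary codimension}

\subsection{The integral model and its special cycles}
The stack $\M=\M_n$ over $\OO$ classifies triples $(E,A,\mathcal F)$. Here $E$ is
an elliptic curve with $\OO$-action of signature $(1,0)$, and $A$ is a principally
polarized abelian scheme of dimension $n$ with a compatible $\OO$-action. The
subbundle $\mathcal F\subset\Lie A$ has corank one, and $\OO$ acts on $\mathcal F$
through the structure map and on $\Lie A/\mathcal F$ through its conjugate. This
stack is the disjoint union of the stacks $\M_{\mathcal V}$ of \cite{ES}. We use
the following facts from \cite[\S\S2--3]{Ho1} and \cite[\S\S2--3]{BHKRY}.
\begin{enumerate}
\item[(a)] $\M^*$ is regular, proper and flat, and $A$ extends to a semi-abelian
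scheme $G$. The components of $\M^*(\C)$ are of the form $X^*$, up to a finite
group acting trivially.
\item[(b)] Up to a finite group quotient, which we suppress, a boundary component
is an abelian scheme $\B=E_B\otimes\Lambda$ over a finite \'etale $\OO$-stack, with
$E_B$ a CM elliptic curve. The completion of $\M^*$ along $\B$ is that of a line
bundle on $\B$ along its zero section. A vector $\lambda\in\Lambda$ is a
homomorphism from $E$ to the abelian part of $G$. It lifts to the Raynaud extension
exactly over the kernel of the induced map $\lambda\colon\B\to E_B$.
\item[(c)] For $m>0$, the stack $\Zed(m)$ of $\OO$-linear maps $E\to A$ of norm $m$
is finite and unramified over $\M$, and is \'etale locally a Cartier divisor.
\item[(d)] The inverse image $\Exc$ of the reduced singular locus of Pappas's model
is a Cartier divisor disjoint from the boundary. The line bundle
$\omega^{-1}=\Lie E\otimes(\Lie G/\mathcal F)$ is the dual tautological bundle over
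$\C$, extended across $B$ by the trivialization $(z,e)=1$.
\end{enumerate}

For connected $S\to\M^*$, the lattice $L(S)=\Hom_\OO(E_S,G_S)$ is positive
definite. Let $\Zed^*(T)$ be the stack of $\x\in L(S)^r$ with $T(\x)=T$. More
generally, $\Zed^*(Y)$ classifies form-preserving maps $Y\to L(S)$ from a Hermitian
module $Y$. Since $E$ is proper, homomorphisms $E\to G$ over a complete base can be
read off from formal completions, and there $G$ agrees with its Raynaud extension.
By (b), the completion of $\Zed^*(T)$ along $\B$ is the pullback of
$\coprod_{T(\lam)=T}\ker\lam$. Also, homomorphisms extend from the generic point of
a discrete valuation ring. So $\Zed^*(T)$ is finite and unramified over $\M^*$, and
(c) holds for $\Zed^*(m)$.

Replacing $E$ by $E\otimes\mathfrak a$, for a fractional ideal $\mathfrak a$, is an
automorphism of $\M^*$, which we call a \emph{twist}. It replaces $L$ by
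$\Hom(N(\mathfrak a)^{-1/2}\mathfrak a,L)$. Hence each coordinate in a frame
defines a twist of one of the divisors $\Zed^*(m)$.

Put $\N=\omega^{-1}(\Exc)$. The next lemma is a global form of a result of Howard
\cite{Ho2}.

\begin{lemma}\label{lem:normal}
For $m>0$, the normal bundle of $\Zed^*(m)\to\M^*$ is isomorphic to $\N$. For a
suitable identification of $\N_\C$ with the dual tautological bundle, the
isomorphism is $ds_x$ on the branch of $x$.
\end{lemma}
\begin{proof}
Write $\OO=\Z[\pi_0]$ and $\jmath=\pi_0\otimes1-1\otimes\pi_0$. On Pappas's model,
the equation $\jmath\Lie A=0$ defines the singular locus as a set. Its zero scheme
lies in the \'etale moduli stack of signature $(n,0)$, and $\sqrt{-D}=0$ on it, as
one sees by taking traces. So it is reduced. Therefore
$\jmath\colon\Lie A/\mathcal F\to\Lie A$ has zero scheme $\Exc$, and it embeds
$(\Lie A/\mathcal F)(\Exc)$ as a line subbundle of $\Lie A$.

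On the first-order neighbourhood of a branch of $\Zed(m)$, the universal $x$
extends to de Rham homology. By Grothendieck--Messing theory, the branch is the zero
scheme of the induced map from the Hodge filtration $\jmath H_1^{\rm dR}(E)$ to
$\Lie A$. This map lands in our line subbundle, so it is a section of $\N$. We get
a surjection from $\N^{-1}$ to the conormal line bundle, hence an isomorphism. Over
$\C$ the section is a fixed multiple of $s_x$.

At the boundary the completed rings have the form $R[[q_B]]$, with $R$ flat over
$\Z$. The isomorphism is given by a unit of $R((q_B))$. By (d) this unit and its
inverse have no pole in characteristic zero, so it is a unit of $R[[q_B]]$.
\end{proof}

Let $\widehat\N$ be $\N$ with the metric $e^{\gamma_0}\|\cdot\|^2$. Then $\xi(x,t)$
induces on the normal bundle of its divisor the metric of $\widehat\N-(0,\log t)$.
The class $\widehat\N$ is compatible with the map $\M_n^*\to\M^*_{n+1}$ given by
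$A\mapsto A\times E$. A twist changes it by the torsion class
$(\bar{\mathfrak a},-\log N(\mathfrak a))$, which we may ignore.

\subsection{Classes in arithmetic Chow groups}
Let $\CH$ be the space of pairs $(Z,g)$, with $Z$ a complex linear combination of
codimension $r$ cycles and $g$ any $(r-1,r-1)$-current on $\M^*(\C)$, modulo the
complex span of the usual relations \cite{GS}. This is the version with currents
considered in \cite{BKK}; for $r=1$ it contains the group used in \cite{ES}. The
\emph{curvature} of $(Z,g)$ is $dd^cg+\delta_Z$. Smooth Hermitian line bundles act
on these groups by commuting operators. Let $h$ be the operator of the smooth bundle
$\widehat\N-(0,\psi)$, whose curvature is $\Omega_0$.

We handle improper intersections by the algorithm of St\"uckrad and Vogel
\cite{SV}. Fix a frame, and let $T_j$ be the restriction of $T$ to the first $j$
summands. Let $S$ be a prime cycle on $\Zed^*(T_{j-1})$. The base change of
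$\Zed^*(T_j)$ to the normalization of $S$ is finite, unramified and locally cut out
by one equation. So it is the disjoint union of a divisor $S'$ and an \'etale cover
$S''$. Put $\Delta[S]=[S']+h[S'']$, pushed forward to $\Zed^*(T_j)$, and set
\[
\V_j=\Delta^j[\M^*].
\]
This is a polynomial in $h$ whose coefficients are cycles, and it depends only on
the flag in $k^r$ defined by the frame. If $h$ is read as $c_1(\N)$, then $\Delta$
is the refined intersection with a divisor, by Lemma~\ref{lem:normal}. Thus $\V_r$
is the part of the product of the $r$ divisors carried by $\Zed^*(T)$, which is the
cycle class of \cite{KR}.

Let $\Vh_j$ be the class obtained by replacing $h^i[S]$ by $h^i\cdot(S,0)$. The same
algorithm for the divisors $\ker\lambda_j$ gives classes $\Vh_j^B(\lam)$ on $\B$.
Near the boundary, $\V_j$ is the pullback of the sum of the corresponding cycles.

Let $\ah(\lambda)$ be the pullback along $\lambda\colon\B\to E_B$ of the origin
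with its Green function $\sg$. This Hermitian line bundle on $E_B$ is symmetric and
cubical. Its restriction to the origin is torsion: by Kronecker's limit formula, the
discriminant trivializes its twelfth power isometrically. Consequently, up to
torsion, an isogeny multiplies it by its degree. So $\ah$ extends to a Hermitian
form on $\Lambda_\R$, compatibly with twists, and over $\ker\lambda$ this form
factors through $\Lambda_\R/\C\lambda$. Since $\sg$ has mean zero, we also have
$\ah(\lambda)^2=0$, first for $\lambda\in\Lambda$ and then on $\Lambda_\R$ by
polynomiality. Define $\widehat\Phi_j$ and $\widehat Q_j$ by \eqref{eq:Q}, with
$\ah$ and $-\tr\ah$ in place of $\sa$ and $\nu$. Because $\ah(\lambda)^2=0$, the
class $\widehat Q_0$ equals \eqref{eq:bdy}.

\begin{definition}
With $i\colon\B\to\M^*$ the inclusion, put
\[
\ZK(T,v)=\Vh_r+\sum_{\B}\sum_{T(\lam)=T}i_*\widehat Q_0+(0,g(T,v)).
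\]
\end{definition}

By \eqref{eq:green}, the curvature of this class is
$\sum_\x\varphi_1\cdots\varphi_r$. It does not depend on $\psi$: by Green's
equation, a variation $\dot\psi$ changes $g$ by $(r-\rk T)\dot\psi\,\delta'_T$, and
it changes $\Vh_r$ by the opposite amount. For $r=1$ we recover the classes of
\cite{ES}, with the constant term normalized as in \cite{BHKRY}.

Lemma~\ref{lem:normal} and the definition of $\sg_j$ give
\begin{equation}\label{eq:VB}
\ah(\lambda_j')\Vh^B_{j-1}=\ah(\lambda_j)\Vh^B_{j-1}
=\Vh^B_j+(0,\delta^B_{j-1}\sg_j).
\end{equation}
For $\lambda_j=0$, apply the lemma in $\M^*_{n+1}$, where $\B$ is the kernel of a
vector of norm one. Combining \eqref{eq:VB} with the recursion \eqref{eq:Q}, we
obtain
\begin{equation}\label{eq:alt}
\ZK(T,v)=\Vh_r+\sum_{j=1}^r\Big((0,g_j^\circ)+
\sum_{\B,\lam}t_j^{-1}\,i_*\big(\widehat\Phi_{>j}\Vh^B_{j-1}\big)\Big).
\end{equation}

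For $T\ge0$, let $\iota$ be the index in $\OO^r/\ker T$ of the sum of the
non-degenerate summands of the frame.

\begin{proposition}\label{prop:frame}
The classes $\Vh_r-(0,\log\iota\cdot\delta_T')$ and $\ZK(T,v)$ are independent of
the frame. In particular $\ZK(\gamma^*T\gamma,v)=\ZK(T,\gamma v\gamma^*)$ for
$\gamma\in GL_r(\OO)$.
\end{proposition}
\begin{proof}
The class \eqref{eq:bdy} is independent of the frame, since a change of frame has
determinant of absolute value one. The ratio $|J(\bb)|^2/\iota$ is also independent
of the frame. By Proposition~\ref{prop:basis}, it suffices to prove the first
assertion, with $T\ge0$.

The generic fibre of $\Zed^*(T)$ is locally cut out by linear equations. So the
horizontal part of $\V_r$ is $h^{r-\rk T}\mathcal H$, where $\mathcal H$ is the
closure of the generic fibre. Fix a prime $p$. For a basis $\bb$ of
$\OO_{(p)}^r$, consider the class
\begin{equation}\label{eq:vert}
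\V_r^{\rm vert}-\dv\big(\overline{J(\bb)}\big)\cdot h^{r-\rk T-1}\mathcal H
\end{equation}
in the Chow group of the fibre of $\Zed^*(T)$ over $p$, omitting the last term if
$T>0$. We claim that it is independent of $\bb$. This is clear for triangular
changes. As $\OO_{(p)}$ is semi-local, it remains to exchange $b_j$ and $b_{j+1}$.

Let $S$ be the normalization of a component of $\V_{j-1}$. \'Etale locally on
$\Zed^*(T_{j+1})$ we have two equations $s_1,s_2$ on $S$. If one of them vanishes
identically, their order is irrelevant. Otherwise, use the fact that the divisors of
the tame symbols of $(s_1,s_2)$ sum to zero \cite[Chow Homology, the key
formula]{St}. It shows that the old result of the two steps minus the new one is
\[
\sum_W\Big((m_1-m_2)\,h[W]+\dv_W\big(s_1^{m_2}/s_2^{m_1}\big)\Big).
\]
Here $W$ runs over the common components of the two divisors, and $m_1,m_2$ are
their multiplicities. By Lemma~\ref{lem:normal}, $s_1^{m_2}/s_2^{m_1}$ is a global
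rational section of $\N^{m_2-m_1}$ on $W$. So a vertical $W$ contributes zero to the
Chow group of the fibre.

A horizontal $W$ occurs only if $b_{j+1}=cb_j\ne0$ modulo $\ker T$ and the earlier
vectors. In that case all horizontal components of $\Zed^*(T_{j+1})$ occur, with
$m_1=m_2=1$ and $s_2/s_1=\bar c$. The exchange therefore adds $\dv(\bar c)\cdot W$.
The later steps $\Delta$ respect rational equivalence and commute with intersection
with $\dv(\bar c)$, by \cite[\S2.4]{Fu}, and $\dv(\bar c)$ kills vertical classes.
Hence $\V_r^{\rm vert}$ changes by $\dv(\bar c)\cdot h^{r-\rk T-1}\mathcal H$. Since
$J$ is multiplied by $\pm c$, the claim follows.

Now fix a frame, and for each $p$ choose local generators of its summands. The
resulting values of $J$ generate a fractional ideal $\mathfrak j$, whose norm is the
value of $|J|^2$ on the frame. As $(\bar{\mathfrak j},-\log N(\mathfrak j))$ is
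torsion, the sum over $p$ of the classes subtracted in \eqref{eq:vert} equals
$(0,\log|J|^2\delta'_T)$. This proves the proposition.
\end{proof}

\subsection{Divisors on a special cycle}
A \emph{curve} will mean the spectrum of a ring of integers, or a smooth projective
curve over a finite field. The divisor case enters in the following form.

\begin{theorem}[{\cite[Theorem B]{BHKRY}, \cite[Theorems 1.3 and 1.4]{ES}}]
\label{thm:input}
Let $n\ge3$, and let $C\to\M^*$ be a curve whose generic point maps to $\M$. Then
\[
\Theta_C(\tau)=\sum_{m\in\Z}\widehat\deg\big(\ZK(m,v)|_C\big)\,q^m
\]
is a modular form of weight $n$ and character $\chi^n$ for $\Gamma_0(D)$.
\end{theorem}

Indeed, \cite{BHKRY} gives this for Bruinier's Green functions, with constant term
$\widehat\omega^{-1}+(\Exc,-\log D)=\widehat\N-(0,\log4\pi)$. By \cite{ES}, the
difference is a finite sum of components of smooth forms that have trivial
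principal part and whose images under the lowering operator have moderate growth.
Such forms are $\prec\|v\|$, by the first part of the proof of
Lemma~\ref{lem:sturm}.

Let $Y$ be a positive definite lattice, and pull back $\ZK(m',v)$ to $\Zed^*(Y)$ as
a Hermitian line bundle with real coefficients. Each branch of the divisor, each
boundary vector and each summand of the Green function has an orthogonal projection
$\mu\in Y^\vee$. Let $\Lh(m,\mu,v)$ be the factor with projection $\mu$, where
$m=m'-(\mu,\mu)$. By \eqref{eq:poisson} its metric is smooth up to a negligible
term. Its curvature is a coefficient of the Kudla--Millson theta series of
$Y^\perp$.

On a normal integral base, a branch that contains the base contributes
$\widehat\N-(0,\log4\pi v)$, exactly as $x=0$ does. Translation by $Y$ therefore
shows that on such a base $\Lh(m,\mu,v)$ depends only on $\mu\in Y^\vee/Y$.

Call a linear functional $\alpha$ on $\CH$ \emph{admissible} if
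$\alpha(0,g)=\int g\wedge\eta$ for some closed smooth form $\eta$ on $\M^*(\C)$.

\begin{proposition}\label{prop:jac}
Let $S$ be a prime cycle on $\Zed^*(Y)$ that is either vertical or a horizontal
irreducible component. Suppose it has codimension $r-1-i$ in $\M^*$, and let
$\alpha$ be admissible. Then the series
\[
f_\mu(\tau)=\sum_m\alpha\big(h^i\cdot\Lh(m,\mu,v)\cdot S\big)q^m
\]
converge absolutely and are $\prec\|v\|$. The vector $(f_\mu)$ has weight
$n-\rk Y$ for the representation $\chi^n\bar\omega_Y$.
\end{proposition}
\begin{proof}
We first prove the same statement for the degree on a curve $C\to\Zed^*(Y)$, in two
cases. We may replace $C$ by a finite cover.

\emph{Curves meeting the interior.} Let $Y'$ be an $\ell$-neighbour of
$Y_1=Y\oplus\OO^N$, with $N\ge1$ and $\ell$ different from the characteristic of
$C$. Since $\ell\nmid d(Y)$, there is a splitting
\[
G\times E^N\sim G^\perp\times(E\otimes Y_1)
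\]
up to isogeny of degree prime to $\ell$. Replacing $Y_1$ by $Y'$ gives a
semi-abelian scheme $G'$, related to $G\times E^N$ by an $\ell$-power
quasi-isogeny. Its generic fibre is principally polarized, because $Y'$ is self-dual
at $\ell$. It also inherits the subbundle $\mathcal F\oplus\Lie E^N$. By properness
we obtain a map $C\to\M^*_{n+N}$.

Over every $C$-scheme, $\Hom_\OO(E,G')$ is obtained from $\Hom_\OO(E,G)\oplus\OO^N$
by replacing the summand $Y_{1,\ell}$ by $Y'_\ell$. So it consists of the vectors
$x^\perp+w$, where $x\in\Hom_\OO(E,G)$ has component $x^\perp$ orthogonal to $Y$,
and $w\in Y'^\vee$ lies in the class of the projection of $x$. The lattices at the
complex points and the boundary lattices are modified in the same way.

The modification affects only a factor with good reduction. It therefore preserves
toric parts and monodromy pairings, and hence the pullback of the boundary divisor.
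It preserves $\Lie G/\mathcal F$ with its metric, since $E\otimes Y_1$ has signature
$(\rk Y_1,0)$. It also preserves the pullback of $\OO(\Exc)$. Indeed, away from
$\ell$ the two maps to $\M_{n+N}$ factor through an \'etale Hecke correspondence, on
which the two pullbacks of $\Exc$ agree. Thus $\widehat\N|_C$ is unchanged. Comparing
terms, the series of Theorem~\ref{thm:input} for the new map is
\begin{equation}\label{eq:nb}
\Theta_C=\sum_{\mu\in Y^\vee/Y}f_\mu\,\theta_{Y',\mu}.
\end{equation}

The branches containing $C$ contribute to $f_\mu$ a definite theta series times the
degree of $\widehat\N-(0,\log4\pi v)$. All other contributions are non-negative,
being intersection multiplicities, boundary multiplicities or values of $\xi$. This
justifies the rearrangement in \eqref{eq:nb}. Evaluating at $\tau=iv$, we see that
$f_\mu$ converges absolutely and is $\prec\|v\|$ for $v\le1$. For $v\ge1$ the same
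bound holds, because each non-negative term, multiplied by $|q^m|$, is non-increasing
in $v$.

Let $\gamma\in\Gamma_0(D)$. By \eqref{eq:nb} and Theorem~\ref{thm:input}, the
$\OO^\times$-invariant vector $f|\gamma-\chi^n\bar\omega_Y(\gamma)f$ pairs to zero
with every $\theta_{Y'}$. It vanishes by Lemma~\ref{lem:span}.

\emph{Vertical curves in the boundary.} Here $Y\subset\Lambda$, and
$P(\lambda)=\deg\ah(\lambda)|_C$ is a Hermitian form with $Y$ in its kernel. Since
$dd^cy=\nu-\delta_B$, the normal bundle of $\B$ is numerically equivalent to
$-\tr\ah$ on the generic fibre, and hence on every fibre. So $f_\mu$ is the theta
series of $Y^\perp$ with coefficient $P-(4\pi v)^{-1}\tr P$. It has the required
weight, and it has the required type because $\Lambda$ is self-dual.

\emph{The general case.} Choose a proper, generically finite surjection $S_1\to S$
with $S_1$ a normal integral projective scheme. Call a Hermitian line bundle on $S$,
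with real coefficients, \emph{flat} if its curvature is zero. The pullbacks of flat
classes to $S_1$ span a finite-dimensional space, since $\Pic S_1$ is finitely
generated. We claim that such a pullback vanishes if it has degree zero on all curves
of the two kinds above.

If $S$ is vertical, this holds because numerically trivial line bundles over a
finite field are torsion. If $S$ is horizontal, the class on the generic fibre lies
in $\Pic^0\otimes\R$, and its height vanishes on the algebraic points of a dense open
set. Every point of the Albanese variety is a sum of boundedly many differences of
such points. So the associated N\'eron--Tate homomorphism is bounded, hence zero, and
the generic class vanishes. Our class is then given by a vertical divisor and a
locally constant function. By Zariski's lemma it comes from the ring of integers of
the field of constants. It has degree zero there, and so vanishes by Dirichlet's unit
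theorem and the finiteness of the class group.

By the claim and the projection formula, the functional
$\Lh\mapsto\alpha(h^i\cdot\Lh\cdot S)$ is a finite combination of degrees on such
curves, plus a functional $\alpha'$ that kills flat classes. On functions, $\alpha'$
is a smooth measure plus finitely many Dirac masses at interior points. It has total
mass zero on each component of the compact K\"ahler orbifold $S(\C)$. So this measure
is $dd^c\Xi$ for an integrable form $\Xi$ that is smooth away from those points.

The difference $\alpha'(\Lh)-\int c_1(\Lh)\wedge\Xi$ kills functions and flat
classes, so it depends only on the cohomology class of $c_1(\Lh)$. After adding a
harmonic form to $\Xi$, it vanishes. The series for $\alpha'$ is thus the integral of
the Kudla--Millson theta series of $Y^\perp$ against $\Xi$. This has the required
transformation law, and it converges with the required bound by the proof of
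Lemma~\ref{lem:est}.
\end{proof}

\subsection{Modularity}
Fix an admissible $\alpha$ and a frame. After a twist we may assume that $P_r=\OO$.
Suppose $T_{r-1}\ge0$, and let $Y$ be its positive definite quotient. For
$\mu\in Y^\vee$, let $T_{m,\mu}$ be the extension of $T_{r-1}$ whose last vector has
projection $\mu$ and norm $m+(\mu,\mu)$. For $T=T_{m,\mu}$, the definition of
$\Delta$ gives
\begin{equation}\label{eq:last}
\Vh_r+(0,g_r^\circ)+\sum_{\B,\lam}t_r^{-1}i_*\Vh^B_{r-1}
=\Lh(m,\mu,t_r/4\pi)\cdot\V_{r-1}.
\end{equation}
The left side is zero for every $T$ not of this form. Let $f_\mu$ be the generating
series in $m$ of the values of $\alpha$ on \eqref{eq:last}. By linearity,
Proposition~\ref{prop:jac} applies to $f=(f_\mu)$.

For $T\ge0$ put $d(T)=d(\OO^r/\ker T)$ and
\[
\beta(T)=\alpha\big(\Vh_r-(0,\log\iota\cdot\delta_T')\big).
\]
By Proposition~\ref{prop:frame}, $\beta(T)$ depends only on the $GL_r(\OO)$-class of
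$T$, and it may be computed in any frame.

\begin{lemma}\label{lem:growth}
We have $\beta(T)\prec d(T)$.
\end{lemma}
\begin{proof}
There are finitely many classes with $d(T)\le R$, so we may put
\[
\beta^*(R)=1+\max_{d(T)\le R}|\beta(T)|.
\]
Let $T\ne0$ with $d(T)\le R$. Minkowski's theorem, applied to the dual of
$\OO^r/\ker T$, gives a saturated sublattice $Y$ of corank one with
$d(Y)\ll R^{1-1/r}$. By Hermite reduction, there is a frame whose first $r-1$
summands span the preimage of $Y$, with $\tr T_{r-1}\ll d(Y)$, and with all $P_j$ in
a fixed finite set. This is the step that requires frames with non-free summands. We
twist as above, which does not change $d(Y)$.

Represent each class of $Y^\vee/Y$ by a vector $\mu=-\sum_{i<r}u_{ir}x_i$ with the
$u_{ir}$ bounded. Then $T$ is equivalent to some $T_{m_0,\mu}$, with
$m_0=d(T)/d(Y)$. Write
\[
f_\mu=\sum_{m\ge0}\beta(T_{m,\mu})q^m+f_\mu^- .
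\]
Apply Lemma~\ref{lem:est} in our frame, with these $u_{ir}$, with the other
off-diagonal entries of $u$ equal to zero, and with $t_1=\dots=t_{r-1}=1/d(Y)$. For
this choice $|q^{T_{m,\mu}}|\asymp e^{-mt_r/2}$. We have $\iota\prec d(Y)$, and
\eqref{eq:VB} shows that $\alpha(i_*\Vh^B_{r-1})$ grows polynomially in $\lam$. It
follows that the sums of the absolute values of the terms of $f^-$ and of
$\partial f/\partial\bar\tau$ are $\prec R\|v\|$ on $\HH_1$, uniformly in $T$.

Let $M$ be the constant of Lemma~\ref{lem:sturm} for the resulting exponent and the
finitely many possible weights. For $0\le m\le M$ we have
$d(T_{m,\mu})\le(M+1)d(Y)$. So, for a constant $C$ independent of $T$, the lemma
applies to $f$ divided by $CR^C\beta^*(CR^{1-1/r})$, with $N=Dd(Y)$. Extracting the
coefficient of $q^{m_0}$ at height $v=1/m_0$, we find
\[
\beta^*(R)\le C'R^{C'}\beta^*(CR^{1-1/r}).
\]
For large $R$ this gives $\beta^*(R)\le R^{C'+1}\beta^*(R^{1-1/(2r)})$. By iteration,
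$\beta^*(R)\ll R^{2r(C'+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the standard frame, and let $\alpha$ be admissible. Since $d(T)\prec1+\tr T$,
Lemmas~\ref{lem:est} and~\ref{lem:growth} show that $\alpha(\TK_r)$ converges
absolutely to a smooth function $\prec\|v\|$. The same is true of the series formed
from each summand of \eqref{eq:alt}. The function $\alpha(\TK_r)$ is invariant under
integral translations, and under $GL_r(\OO)$ by Proposition~\ref{prop:frame}.

Consider the action of $\Gamma_0(D)$ on \eqref{eq:alt}. In a summand with $j<r$, the
last vector occurs only in the factor $\varphi_r$ or $\widehat\Phi_r$. The other
factors depend only on coordinates of $v$ that $\Gamma_0(D)$ preserves. By (J), the
sum over the last vector has weight $n$ and character $\chi^n$. For $g_j^\circ$ this
is an identity of measures on $X$, and it persists on $X^*$ because these currents
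have no mass on the boundary. By \eqref{eq:last}, the remaining terms sum to
\[
\sum_{T_{r-1}\ge0}\ \sum_{\mu\in Y^\vee/Y}f_\mu(\tau_{rr})
\sum_{x_r\in\mu+Y}q^{T(x_1,\dots,x_r)},
\]
where $x_1,\dots,x_{r-1}$ are the given generators of $Y$. This has weight $n$ and
character $\chi^n$, by Proposition~\ref{prop:jac} and (J). Lemma~\ref{lem:gen} now
shows that $\alpha(\TK_r)$ is a modular form.

It remains to deduce \eqref{eq:meaning}. Let $I\subset\CH$ be spanned by the classes
$(0,g)$ and by the pushforwards of products of $r-1$ classes $\ah(\lambda)$. Modulo
currents, $I$ is finite-dimensional. Every functional that kills $I$ is admissible,
and it sends $\TK_r$ to a holomorphic modular form. These forms make up a
finite-dimensional space. Hence the $\ZK(T,v)$ span a finite-dimensional space modulo
$I$, and so also modulo currents. Lift a basis of the latter space to classes
$\widehat Z_i$ with smooth curvature, and write
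\[
\ZK(T,v)=\sum_ic_i(T,v)\widehat Z_i+(0,s_T(v)).
\]
Each $c_i(T,v)$ is the value of a fixed admissible functional, so
$f_i=\sum_Tc_i(T,v)q^T$ is modular.

The currents $g$ with $(0,g)=0$ satisfy $dd^cg=0$, so they form a finite-dimensional
space modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. Let $\Pi$ be
the Hodge-theoretic projection from test forms onto the closed forms that annihilate
this space. Replacing $s_T$ by $s_T\circ\Pi$ does not change its class. The value of
$s_T(v)$ on any test form is then given by a fixed admissible functional. By the
Banach--Steinhaus theorem, $s(\tau)=\sum s_T(v)q^T$ converges weakly to a current,
and its values are modular forms. Finally, $dd^cs$ is the Kudla--Millson theta form
minus a smooth form. So $s=s\circ\Pi$ is smooth off the boundary, by elliptic
regularity.
\end{proof}

\subsection{Holomorphic projection}
For a holomorphic cusp form $F$ of weight $n$, the moderate growth in
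\eqref{eq:meaning} allows us to define the arithmetic theta lift
\[
\langle\TK_r,F\rangle=\sum_i\langle f_i,F\rangle_{\rm Pet}\,\widehat Z_i
+\big(0,\langle s,F\rangle_{\rm Pet}\big)\in\CH .
\]
The last integral converges weakly. Off the boundary, the curvature of this class is
the Kudla--Millson lift of $F$, which is smooth.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $F_1,\dots,F_a$ be an orthonormal basis of the holomorphic cusp forms of weight
$n$. Extend it to a basis $F_1,\dots,F_b$ of all holomorphic modular forms by adding
forms orthogonal to cusp forms. The preceding proof shows that
$\TK_r=\sum_lz_lF_l$ modulo $I$, for classes $z_l\in\CH/I$.

For $l\le a$, the class $\widehat z_l=\langle\TK_r,F_l\rangle$ lifts $z_l$. For
$l>a$, choose any lift $\widehat z_l$ with smooth curvature. Define $\ZB(T)$ as the
$T$-th coefficient of $\TB_r=\sum_l\widehat z_lF_l$. This series is holomorphic and
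modular, and its coefficients agree with those of $\TK_r$ modulo $I$. The difference
$\TK_r-\TB_r$ is modular by Theorem~\ref{thm:main}, and it is orthogonal to
$F_1,\dots,F_a$ by construction.
\end{proof}

\end{document}
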